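\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[letterpaper,margin=26mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\parskip 6pt

\title{Modular $L$-Functions and Twisted Horocycle Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The approximate functional equation evaluates the $L$-function of a
fixed cusp form at height $T$ in about $T$ operations, and Vishe
lowered the exponent to $7/8$. We lower it to $2/3$ by tabulating
oscillatory integrals along nearly horocyclic arcs, one scale at a
time. At no greater cost we obtain the $L$-function on a whole
interval of length $T^{2/3}$.

The method extends to twists by characters of any modulus $q\le T^2$,
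prime or not, and to newforms of squarefree level $\ell\le T$. The cost
is then $(\ell q^2T^2)^{1/3+\varepsilon}$, so that the square root of
the analytic conductor is replaced by its cube root.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Numerical tests of the Riemann hypothesis and of the statistics of
zeros require values of $L$-functions high on the critical line. The
standard tool is the approximate functional equation, whose length is
the square root of the analytic conductor (see \emph{e.g.}~\cite{Rub}).
For a cusp form of level $\ell$, twisted by a character of modulus $q$
prime to $\ell$, the analytic conductor at height $T$ is of size
$\ell q^2T^2$. One value thus costs about $\sqrt{\ell}\,qT$ operations.

For the Riemann zeta function the square root barrier was passed by
Sch\"onhage and by Heath-Brown, and Hiary reached the exponent $4/13$;
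see~\cite{Hia} and the history given there. These methods replace short
pieces of the Dirichlet series by exponential sums with polynomial
phase, and they do not apply to the coefficients of a general cusp
form. For a fixed holomorphic or Maass cusp form, Vishe~\cite{Vis1}
obtained the exponent $7/8$ in $T$ by a geometric method. He writes the
$L$-value as an integral along a long curve in
$\Gamma\backslash SL_2(\mathbb{R})$, cuts the curve into arcs, and
treats nearby arcs together. This is the smallest exponent for general
cusp forms that we know of in the literature. In~\cite{Vis2} he obtained
a saving in $q$ for moduli which factor suitably.

A second problem is to compute many values at once. The fast Fourier
transform does this efficiently once the family is as large as the
approximate functional equation is long~\cite{OS,Boo,Pla}. For a fixed
cusp form this calls for an interval of length about $T$.

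Our aim is to replace the square root by the cube root in both
problems. Let $\lambda(n)$ be the normalized Fourier coefficients of
$f$, and set
\[
  L(s,f,\chi)=\sum_{n\ge1}\lambda(n)\,\chi(n)\,n^{-s}.
\]
We count bit operations on a random access machine. In the following
statements $A>0$ and $\varepsilon>0$ are fixed, $T$ is sufficiently
large, and the algorithms are deterministic.

\begin{theorem}\label{thm:fixed}
Let $f$ be a fixed holomorphic or Maass cusp form, given as in
Section~\ref{sec:lift}, and let $1\le q\le T^2$. In
$O\bigl((qT)^{2/3+\varepsilon}\bigr)$ operations one can build a table
with the following property. For every primitive character
$\chi \bmod q$ and every $t$ with
\[
  |t-T|\le T^{2/3}q^{-1/3},
\]
the value $L(\frac12+\I t,f,\chi)$ is obtained from the table, with
error at most $T^{-A}$, in $O(T^{\varepsilon})$ operations.
\end{theorem}

\begin{theorem}\label{thm:level}
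Fix an even weight $k\ge2$. Let $f$ be a normalized newform of weight
$k$ on $\Gamma_0(\ell)$ with $\ell\le T$ squarefree, given by its first
$\lceil 2\ell\log^2T\rceil$ coefficients, and let $1\le q\le T^2$. The
values $L(\frac12+\I T,f,\chi)$ for all primitive $\chi\bmod q$ can be
computed with error at most $T^{-A}$ in
\[
  O\bigl((\ell q^2T^2)^{1/3+\varepsilon}\bigr)
\]
operations. The implied constant depends only on $k$, $A$ and
$\varepsilon$.
\end{theorem}

We take from Vishe the integral along a long curve and the idea of
sharing work between nearby arcs. Integrals of this kind were used for
subconvexity by Venkatesh~\cite{Ven}; see also~\cite{FFT} for twisted
horocycle integrals. Two further points give the exponent $2/3$. First,
when an arc of length $N$ carries a smooth weight, sliding it along
itself changes the integral by an explicit phase and a slowly varying
factor. All such integrals are therefore described by about $N^2$
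samples, although the group has dimension three. Second, each sample
can be computed from a few samples for shorter arcs. This recursion is
in the spirit of the butterfly algorithm~\cite{MB,CDY}, and our use of
splines in evaluating Fourier integrals is as in~\cite{Bey}. The optimal
length $N=T^{1/3}$ is the one familiar from Jutila's proof~\cite{Jut}
of Good's subconvexity bound.

The plan is the following. Section~\ref{sec:forms} recalls what we need
about cusp forms and gives the integral representation. In
Section~\ref{sec:tables} we construct the tables for a fixed form and
compute a single value. Section~\ref{sec:higher} treats twists,
intervals and growing level, and completes the proofs. Facts about
splines and about the archimedean factors are collected in
Appendices~\ref{app:spline} and~\ref{app:arch}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cusp Forms and $L$-Functions}\label{sec:forms}

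Until Section~\ref{sec:level} the form $f$ is fixed, and implied
constants may depend on $f$, $A$ and $\varepsilon$. The symbol $\tO$
hides a fixed power of $\log T$. A quantity is \emph{negligible} if it
is $O(T^{-C})$ for every $C$. We set
\begin{equation}\label{parameters}
  \eta=\frac{\min(\varepsilon,1)}{5},\qquad
  M=\lceil T^{\eta}\rceil,\qquad
  J=\left\lceil\frac{A+5}{\eta}\right\rceil .
\end{equation}
Thus $J$ is a constant, $\tO(M^4)=O(T^\varepsilon)$, and
$M^{-J}\le T^{-A-5}$.

\subsection{Lift to the Group}\label{sec:lift}

In $G=SL_2(\mathbb{R})$ we write
\[
  n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
  \overline{n}(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad
  a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]
The generators $\mathsf{E}_\pm$ and $\mathsf{H}$ are defined by
$n(x)=\exp(x\mathsf{E}_+)$, $\overline{n}(x)=\exp(x\mathsf{E}_-)$ and
$a(\E^v)=\exp(v\mathsf{H})$.

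Let $\Gamma=\Gamma_1(\ell)$. We consider two kinds of cusp forms $f$ on
$\Gamma$, and attach to each a function $F$ on $\Gamma\backslash G$.
\begin{itemize}
\item Holomorphic forms of weight $k\ge1$ with algebraic coefficients:
  \[
    f(z)=\sum_{n\ge1}\lambda(n)\,n^{\frac{k-1}{2}}\,\E^{2\pi\I nz},
    \qquad
    F(g)=(g_{21}\I+g_{22})^{-k}f(g\I).
  \]
\item Even or odd Maass forms of weight $0$:
  \[
    f(x+\I y)=\sum_{n\ne0}\lambda(n)\,\sqrt{y}\,K_\nu(2\pi|n|y)\,
    \E^{2\pi\I nx},
    \qquad F(g)=f(g\I),
  \]
  where $|\Re\nu|<\frac12$ and $\lambda(-n)=\iota\lambda(n)$ with
  $\iota=\pm1$.
\end{itemize}
The height of $g\in G$ is
$\hgt(g)=\max_{\gamma\in SL_2(\mathbb{Z})}\Im(\gamma g\I)$. Since
$\Im(g\I)$ is the inverse square of the length of the bottom row of
$g$, we have
\begin{equation}\label{height}
  \hgt(gu)\ge\|u\|^{-2}\hgt(g)\qquad(g,u\in G),
\end{equation}
where $\|u\|$ is the operator norm. Cusp forms and their derivatives
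decay rapidly at the cusps~\cite{Bor}. In particular, for every left
invariant differential operator $D$ and every $C>0$,
\begin{equation}\label{bounds}
  DF(g)\ll_D1,\qquad F(g)\ll_C\hgt(g)^{-C}.
\end{equation}

We also need values of $F$. If $\|g\|\le T^{O(1)}$, we move $g\I$ to
the fundamental domain of $SL_2(\mathbb{Z})$ and sum $O(\log T)$ terms
of the Fourier expansion at the corresponding cusp. This gives $F(g)$
to any fixed power of $T^{-1}$ in $\tO(1)$ operations. In the
holomorphic case the coefficients are computable in polynomial time,
because the finitely many forms $f|\gamma$ are fixed elements of
$S_k(\Gamma(\ell))$ with algebraic coefficients (see~\cite{Ste}; in
weight one, multiply by $E_4$ first). In the Maass case we regard $\nu$
and these $O(\log T)$ coefficients as part of the input. All real inputs
are supplied to $O(\log T)$ bits.

\subsection{Integral Representation}

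Put $\omega=1$ in the holomorphic case. In the Maass case fix a
rational $\omega>0$ with $K_\nu(\omega)\ne0$. We set $U=T/\omega$, and
for $0\le b<q$ with $(b,q)=1$ we define
\begin{equation}\label{Phi}
  \Phi_b(v)=F\bigl(n(b/q)\,a(\E^v)\,n(-U)\bigr).
\end{equation}
The matrix in~\eqref{Phi} sends $\I$ to $z=b/q+\E^v(\I-U)$. We have
$\Im z=\E^v$, and a matrix $\gamma\in SL_2(\mathbb{Z})$ with bottom row
$(q,-b)$ gives
\[
  \Im(\gamma z)=\frac{\E^{-v}}{q^2(1+U^2)} .
\]
As $q\le T^2$, the height in~\eqref{Phi} is $\gg\E^{|v|}T^{-6}$.
By~\eqref{bounds},
\begin{equation}\label{tails}
  \int_{|v|\ge8\log T}|\Phi_b(v)|\dd v\ \text{ is negligible},\qquad
  \int_{\mathbb{R}}|\Phi_b(v)|\dd v\ll\log T .
\end{equation}

For primitive $\chi$ we have
$\sum_b\overline{\chi}(b)\E^{2\pi\I nb/q}=\chi(n)\tau(\overline{\chi})$
for all $n$, and the Gauss sum has modulus $\sqrt{q}$. Integrating term
by term for large $\Re s$, we find
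\begin{equation}\label{representation}
  Z_\chi(s):=\sum_b\overline{\chi}(b)\int_{\mathbb{R}}
  \Phi_b(v)\,\E^{(s-\frac12)v}\dd v
  =\tau(\overline{\chi})\,I_\chi(s)\,L(s,f,\chi).
\end{equation}
Here, in the holomorphic case,
\begin{equation}\label{I_hol}
  I_\chi(s)=\Gamma\Bigl(s+\frac{k-1}{2}\Bigr)\,
  \bigl(2\pi(1+\I U)\bigr)^{-s-\frac{k-1}{2}},
\end{equation}
and in the Maass case
\begin{equation}\label{I_Maass}
  I_\chi=I^++\iota\,\chi(-1)\,I^-,\qquad
  I^\pm(s)=\int_0^\infty K_\nu(2\pi y)\,\E^{\mp2\pi\I Uy}\,y^{s-1}\dd y.
\end{equation}
The function $Z_\chi$ is entire, and~\eqref{representation} holds on
$\Re s=\frac12$ by analytic continuation. We check in
Appendix~\ref{app:arch} that
\begin{equation}\label{I_size}
  \bigl|I_\chi(\tfrac12+\I t)\bigr|\asymp T^{-1/2}
  \qquad\text{for }|t-T|\le T^{2/3},
\end{equation}
and that this factor can be computed to any fixed power of $T^{-1}$ in
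$\tO(M)$ operations. It remains to compute $Z_\chi$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Horocycle Integrals Revisited}\label{sec:tables}

\subsection{Block Integrals}

Let $B$ be the cardinal B-spline of order $J+2$. It is nonnegative, of
class $C^J$ and supported in $[0,J+2]$, and its integer translates sum
to $1$. For $1\le N\le U$ we set
\[
  \delta=\delta_N=\frac{N}{U}\le1,\qquad
  X_N=\delta\,\mathsf{H}-\mathsf{E}_+ .
\]
Matrix multiplication gives
\begin{equation}\label{flow}
  a(N)^{-1}\,n(U)\,a(\E^{\delta x})\,n(-U)\,a(N)
  =\exp(xX_N)
  =\begin{pmatrix}
     \E^{\delta x/2}&-\frac{2}{\delta}\sinh\frac{\delta x}{2}\\[1mm]
     0&\E^{-\delta x/2}
   \end{pmatrix}.
\end{equation}
For bounded $x$ this matrix is bounded uniformly in $N$. We define the
\emph{block integral}
\begin{equation}\label{Psi}
  \Psi_N(h)=\int_{\mathbb{R}}F\bigl(h\,\exp(xX_N)\,a(N)^{-1}\bigr)\,
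  B(x)\,\E^{\I\omega Nx}\dd x .
\end{equation}
It is a bounded function on $\Gamma\backslash G$, and it depends
neither on $q$ nor on $\chi$.

The pieces of~\eqref{representation} are values of this one function.
Indeed, put
\[
  h_{b,j}=n(b/q)\,a(\E^{\delta j})\,n(-U)\,a(N)\qquad(j\in\mathbb{Z}).
\]
Substituting $v=\delta(x+j)$, and using~\eqref{flow} and
$T\delta=\omega N$, we obtain
\begin{equation}\label{piece}
  \int_{\mathbb{R}}\Phi_b(v)\,B\Bigl(\frac{v}{\delta}-j\Bigr)\,
  \E^{\I Tv}\dd v
  =\delta\,c_{b,j},\qquad
  c_{b,j}:=\E^{\I\omega Nj}\,\Psi_N(h_{b,j}).
\end{equation}

Long blocks are averages of short ones. Suppose $MN\le U$. Then
$X_{MN}=M\Ad(a(M)^{-1})X_N$, so that
\[
  \exp(xX_{MN})\,a(MN)^{-1}=a(M)^{-1}\exp(MxX_N)\,a(N)^{-1}.
\]
Inserting the refinement relation~\eqref{refine} into~\eqref{Psi}, we
find
\begin{equation}\label{recursion}
  \Psi_{MN}(h)=\sum_{j=0}^{(J+2)(M-1)}p_j\,\E^{\I\omega Nj}\,
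  \Psi_N\bigl(h\,a(M)^{-1}\exp(jX_N)\bigr),
\end{equation}
where $p_j\ge0$ and $\sum_jp_j=1$.

\subsection{Charts}\label{sec:charts}

Near the identity we use the coordinates
\[
  \kappa_N(\alpha,\beta,\xi)=\overline{n}(\beta)\,a(\E^\alpha)\,
  \exp(\xi X_N).
\]
By~\eqref{flow}, the equation $u=\kappa_N(\alpha,\beta,\xi)$ is solved
by
\begin{equation}\label{coordinates}
  \beta=\frac{u_{21}}{u_{11}},\qquad
  \xi=-\frac{1}{\delta}\log\Bigl(1+\delta\,\frac{u_{12}}{u_{11}}\Bigr),
  \qquad
  \alpha=2\log u_{11}-\delta\,\xi .
\end{equation}
If all entries of $u-1$ are at most $\frac1{10}$ in absolute value,
then $|\beta|\le\frac19$, $|\xi|\le\frac18$ and $|\alpha|\le\frac12$,
for every $\delta\in(0,1]$.

Consider the compact set
\[
  \Omega=\bigl\{n(x)\,a(y)\,r\ :\ |x|\le1,\ \tfrac12\le y\le2,\
  r\in SO(2)\bigr\}.
\]
We fix a finite set $\mathcal{K}\subset SL_2(\mathbb{Q})$ such that,
for each $g\in\Omega$, some $g_0\in\mathcal{K}$ makes all entries of
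$g_0^{-1}g-1$ at most $\frac1{20}$ in absolute value. We also fix
representatives $\mathcal{R}$ of $\Gamma\backslash SL_2(\mathbb{Z})$.
A \emph{centre} is a matrix
\[
  c=\gamma_0\,a(2^\mu)\,g_0,\qquad
  \gamma_0\in\mathcal{R},\quad g_0\in\mathcal{K},\quad
  \mu\in\mathbb{Z},\quad 1\le2^\mu\le T^3 .
\]
There are $O(\log T)$ centres.

Let $\|h\|\le T^{O(1)}$. The usual reduction algorithm writes
$h=\gamma\,n(x)\,a(y)\,r$ with $\gamma\in SL_2(\mathbb{Z})$,
$|x|\le1$, $y\ge\frac12$ and $r\in SO(2)$, in $\tO(1)$ operations.
Choose $\mu\ge0$ with $2^{\mu-1}\le y\le2^{\mu+1}$. Then
$n(x)\,a(y)\,r\in a(2^\mu)\,\Omega$, and there are two cases.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item If $2^\mu>T^3$, then by~\eqref{height} every point in the
  integral~\eqref{Psi} has height $\gg T^3/N\gg T^2$. Hence $\Psi_N(h)$
  is negligible.
\item If $2^\mu\le T^3$, then~\eqref{coordinates} gives a centre $c$
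  and a point $(\alpha,\beta,\xi)\in[-\frac12,\frac12]^3$ with
  $\Gamma h=\Gamma c\,\kappa_N(\alpha,\beta,\xi)$.
\end{enumerate}

\subsection{Smoothness}

For a centre $c$ and $(\alpha,\beta,\xi)\in[-1,1]^3$ we define
\begin{equation}\label{psi}
  \psi_{N,c}(\alpha,\beta,\xi)
  =\E^{\I\omega N\xi}\,\Psi_N\bigl(c\,\kappa_N(\alpha,\beta,\xi)\bigr).
\end{equation}
We claim that
\begin{equation}\label{smooth}
  \partial_\alpha^J\psi_{N,c}\ll N^J,\qquad
  \partial_\beta^J\psi_{N,c}\ll N^J,\qquad
  \partial_\xi^J\psi_{N,c}\ll1,
\end{equation}
uniformly in $N$ and $c$.

To see this, shift the variable of integration in~\eqref{Psi} by $\xi$:
\[
  \psi_{N,c}(\alpha,\beta,\xi)=\int_{\mathbb{R}}
  F\bigl(c\,\overline{n}(\beta)\,a(\E^\alpha)\exp(xX_N)\,a(N)^{-1}\bigr)\,
  B(x-\xi)\,\E^{\I\omega Nx}\dd x .
\]
Now $\xi$ occurs only in $B$, which proves the third bound. For the
other two, note that
\[
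  \frac{\mathrm{d}^J}{\mathrm{d}s^J}F\bigl(g_1\exp(sY)\,g_2\bigr)
  =\bigl((\Ad(g_2^{-1})Y)^JF\bigr)\bigl(g_1\exp(sY)\,g_2\bigr).
\]
We apply this with $Y=\mathsf{H}$ and with $Y=\mathsf{E}_-$. In both
cases $g_2$ is a bounded matrix times $a(N)^{-1}$, because
$-1\le x\le J+3$. The eigenvalues of $\Ad(a(N))$ on
$\mathsf{E}_+,\mathsf{H},\mathsf{E}_-$ are $N,1,N^{-1}$. Hence
$\Ad(g_2^{-1})Y$ has coordinates $O(N)$ in this basis,
and~\eqref{bounds} completes the proof of~\eqref{smooth}.

\subsection{Tables}\label{sec:build}

From now on $N\le U$ is a power of $M$. The table $\mathcal{T}_N$ lists
approximate values of $\psi_{N,c}$, for every centre $c$, at the points
of $[-1,1]^3$ with
\[
  \alpha,\beta\in\frac{1}{MN}\,\mathbb{Z},\qquad
  \xi\in\frac1M\,\mathbb{Z}.
\]
It has $\tO(M^3N^2)$ entries. Let $e_N$ be the largest error of an
entry.

Given $\mathcal{T}_N$, we evaluate $\Psi_N(h)$ for $\|h\|\le T^{O(1)}$
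by the following \emph{look-up}. In case~(a) of
Section~\ref{sec:charts} we return $0$. In case~(b) we interpolate
$\psi_{N,c}$ from $J^3$ neighbouring entries and remove the phase
in~\eqref{psi}. This takes $\tO(1)$ operations. By~\eqref{smooth}
and~\eqref{interpolation}, its error is $O(e_N+M^{-J})$.

We compute the entries of $\mathcal{T}_1$ directly from~\eqref{Psi}.
For $N=1$ the integrand has bounded $J$-th derivative on each of the
intervals $[m,m+1]$, $0\le m\le J+1$. Piecewise polynomial quadrature
with step $1/M$ uses $O(M)$ values of $F$ and gives $e_1\ll M^{-J}$.

We compute each entry of $\mathcal{T}_{MN}$ from~\eqref{recursion},
with $O(M)$ look-ups in $\mathcal{T}_N$. Since $\sum_jp_j=1$,
\[
  e_{MN}\ll e_N+M^{-J}.
\]
There are at most $2/\eta$ such steps, so the implied constants
accumulate only a bounded number of times. We conclude that
\begin{equation}\label{table_cost}
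  \begin{gathered}
    \text{$\mathcal{T}_N$ is built in $\tO(M^4N^2)$ operations, and then}\\
    \text{each look-up costs $\tO(1)$ and has error $O(M^{-J})$.}
  \end{gathered}
\end{equation}

Arithmetic with $O(\log T)$ bits is enough for this. All matrices which
occur have norm $T^{O(1)}$, all sums have $T^{O(1)}$ terms, and the
recursion has bounded depth. The maps which we evaluate,
including~\eqref{coordinates}, have Lipschitz constants $T^{O(1)}$. The
discrete choices of $\gamma$, $\mu$ and $g_0$ need satisfy only
inequalities with room to spare, so they can be made from approximate
data. Rounding errors are therefore $O(M^{-J})$ when the number of bits
is a sufficiently large constant multiple of $\log T$.

\subsection{A Single Value}

The exponent is already visible for $q=1$ and $t=T$.
Summing~\eqref{piece} over $j$ gives
\[
  Z_1\bigl(\tfrac12+\I T\bigr)=\delta\sum_jc_{0,j},
\]
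and by~\eqref{tails} only $\tO(T/N)$ terms matter. The total cost is
\[
  \tO\Bigl(M^4N^2+\frac{T}{N}\Bigr).
\]
With $N$ the largest power of $M$ not exceeding $T^{1/3}$, this is
$O(T^{2/3+\varepsilon})$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Twists and Higher Level}\label{sec:higher}

\subsection{Families of Values}\label{sec:family}

We now prove Theorem~\ref{thm:fixed}. Put $\Delta=T^{2/3}q^{-1/3}$.
Then $\Delta\ge1$, $q\Delta=(qT)^{2/3}$ and $T/\Delta=(qT)^{1/3}$. Let
$N$ be the largest power of $M$ with $N\le U/(M\Delta)$; we have
$N\ge1$ because $\eta<\frac13$. It follows that
\begin{equation}\label{choice}
  N\ll\frac{(qT)^{1/3}}{M},\qquad
  \frac{1}{M^2\Delta}<\delta\le\frac{1}{M\Delta}.
\end{equation}

For $|t-T|\le\Delta$ set $\theta=(t-T)\delta$, so that
$|\theta|\le1/M$. We write
$\E^{\I tv}=\E^{\I Tv}\E^{\I\theta v/\delta}$ and expand the second
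factor by~\eqref{exponential}. With~\eqref{tails} and~\eqref{piece}
this gives
\begin{equation}\label{main_sum}
  Z_\chi\bigl(\tfrac12+\I t\bigr)
  =\frac{\delta}{\widehat{B}(\theta)}\,P_\chi(\theta)
  +O\bigl(qM^{-J}\log T\bigr),
\end{equation}
where
\[
  P_\chi(\theta)=\sum_{|j|\le j_0}\sum_b\overline{\chi}(b)\,c_{b,j}\,
  \E^{\I j\theta},\qquad
  j_0=\left\lceil\frac{9\log T}{\delta}\right\rceil .
\]
The omitted terms $|j|>j_0$ involve only $|v|\ge8\log T$. Their sum is
negligible, because the translates of $B$ form a nonnegative partition
of unity.

The precomputation has three steps.
\begin{enumerate}
\item Build $\mathcal{T}_N$. By~\eqref{table_cost} and~\eqref{choice}
  this costs $\tO(M^2(qT)^{2/3})$.
\item Compute every $c_{b,j}$ with $|j|\le j_0$ by one look-up. Here
  $\|h_{b,j}\|\le T^{O(1)}$, and the cost is
  $\tO(qj_0)=\tO(M^2(qT)^{2/3})$.
\item Put $K=Mj_0$, and compute $P_\chi(2\pi m/K)$ for all
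  $\chi\bmod q$ and all $m\bmod K$. This is one discrete Fourier
  transform on
  $(\mathbb{Z}/q\mathbb{Z})^\times\times\mathbb{Z}/K\mathbb{Z}$, and it
  costs $\tO(qK)=\tO(M^3(qT)^{2/3})$. A further transform on
  $(\mathbb{Z}/q\mathbb{Z})^\times$ gives all Gauss sums.
\end{enumerate}
In the last step we proceed as in~\cite{Pla}. We decompose
$(\mathbb{Z}/q\mathbb{Z})^\times$ into cyclic groups, which takes
$\tO(q)$ operations by direct search, and apply Bluestein's
algorithm~\cite{Blu} to each factor. Characters are labelled by their
values on the chosen generators. The whole precomputation costs
$O((qT)^{2/3+\varepsilon})$.

Given $\chi$ and $t$, we interpolate $P_\chi(\theta)$ from $J$
neighbouring stored values. We have $P_\chi^{(J)}\ll qj_0^{J+1}$, and
the stored values have error $O(qj_0M^{-J})$. By~\eqref{interpolation}
the interpolated value also has error $O(qj_0M^{-J})$. Since
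$\delta j_0\ll\log T$ and $|\widehat{B}(\theta)|\asymp1$,
formula~\eqref{main_sum} yields $Z_\chi(\frac12+\I t)$ with error
$O(qM^{-J}\log T)$.

Finally we divide by $\tau(\overline{\chi})\,I_\chi(\frac12+\I t)$,
which takes $\tO(M)$ operations. By~\eqref{I_size} the error in
$L(\frac12+\I t,f,\chi)$ is
\begin{equation}\label{final_error}
  \ll\sqrt{qT}\,M^{-J}\log T\ll T^{-A-3}.
\end{equation}
This proves Theorem~\ref{thm:fixed}. \qed

\subsection{Newforms of Squarefree Level}\label{sec:level}

We turn to Theorem~\ref{thm:level}. Now $\Gamma=\Gamma_0(\ell)$,
$\omega=1$, $U=T$, and constants depend only on $k$, $A$ and
$\varepsilon$. The form entered the preceding argument only through the
bounds~\eqref{bounds}, the cosets $\mathcal{R}$, and the evaluation of
$F$. We make each of these uniform in $\ell$.

\subsubsection{Bounds}

Write $f(z)=\sum a_n\E^{2\pi\I nz}$. By Deligne's theorem~\cite{Del},
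$|a_n|\le2n^{k/2}$. For $m\mid\ell$, the form $f$ is an eigenfunction
of the Atkin--Lehner involution $W_m$ with eigenvalue
\[
  w_m=\prod_{p\mid m}\bigl(-p^{1-k/2}a_p\bigr)=\pm1
\]
(see~\cite{AL}).

Let $\gamma\in SL_2(\mathbb{Z})$ have bottom row $(c,d)$, and put
$m=\ell/(c,\ell)$. Since $\ell$ is squarefree, $(c,m)=1$, and there is
a unique $j$ with $0\le j<m$ and $cj\equiv d\pmod m$. The matrix
$\gamma\left(\begin{smallmatrix}m&-j\\0&1\end{smallmatrix}\right)$ has
determinant $m$. Its diagonal entries are divisible by $m$ and its
lower left entry by $\ell$, so it represents $W_m$. Hence
\begin{equation}\label{AL}
  F(\gamma g)=w_m\,F\bigl(a(1/m)\,n(j)\,g\bigr).
\end{equation}
If $y=\Im(g\I)\ge\frac12$, the right hand side involves $f$ at a point
of imaginary part $y'=y/m\ge1/(2\ell)$. Therefore
\[
  |F(\gamma g)|\le2\sum_{n\ge1}(ny')^{k/2}\E^{-2\pi ny'}
  \ll\sum_{n\ge1}\E^{-\pi ny'}\ll\ell\,\E^{-\pi y/\ell}.
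\]
We obtain
\begin{equation}\label{uniform}
  F(g)\ll\ell\,\exp\bigl(-\pi\hgt(g)/\ell\bigr),\qquad
  DF(g)\ll_D\ell .
\end{equation}
For the second bound, observe that $u\mapsto F(gu)$ is the lift of the
holomorphic function $f|_kg$. This function is $O(\ell)$ on a fixed
neighbourhood of $\I$, and Cauchy's estimate applies.

We used the decay of $F$ only at heights $\gg T^2$ in
Section~\ref{sec:charts}, and at heights $\gg\E^{|v|}T^{-6}$ with
$|v|\ge8\log T$ in~\eqref{tails}. As $\ell\le T$, these contributions
remain negligible by~\eqref{uniform}. The other bounds acquire one
factor $\ell$.

\subsubsection{Cosets}

The pair $(m,j)$ determines the point
$(c:d)\in\mathbb{P}^1(\mathbb{Z}/\ell\mathbb{Z})$ and is determined by
it. It therefore labels the coset $\Gamma\gamma$. Euclid's algorithm
computes this label from $\gamma$, and also produces from the label a
representative with entries $\ell^{O(1)}$. The number of cosets is
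$\prod_{p\mid\ell}(p+1)=\tO(\ell)$. Consequently there are $\tO(\ell)$
centres, and the cost of building $\mathcal{T}_N$ becomes
$\tO(\ell M^4N^2)$.

\subsubsection{Evaluation}

By~\eqref{AL} we need $f(x'+\I y')$ only for $y'\ge1/(2\ell)$, and the
range $y'\ge\log^2T$ is negligible. Cover the remaining range by
$O(\log T)$ bands $Y\le y'\le2Y$, where $Y=2^r/(2\ell)\le\log^2T$ and
$r\ge0$. On such a band we may truncate the Fourier series at
$n_Y=\lceil Y^{-1}\log^2T\rceil$, with negligible error. Only the given
coefficients are needed for this.

We tabulate the truncated series on a grid of spacing $1/(Mn_Y)$ in
$x'\bmod1$ and in $y'$. This requires $\tO(M)$ discrete Fourier
transforms of length $Mn_Y$ for each band, hence $\tO(M^2\ell)$
operations in all. The $J$-th derivatives of the truncated series are
$O(n_Y^{J+k/2+1})$. By~\eqref{interpolation}, we then obtain any value
of $F$ in $\tO(1)$ operations, with error
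\[
  \ll Y^{k/2}\,n_Y^{k/2+1}M^{-J}\ll T^2M^{-J}.
\]

\subsubsection{Choice of Scale}

Let $N$ be the largest power of $M$ not exceeding $(qT/\ell)^{1/3}$.
Our hypotheses give $1\le N\le T$. We take $t=T$, so that $\theta=0$.
Then~\eqref{main_sum} follows directly from~\eqref{piece} and the
partition of unity, and~\eqref{choice} is not needed. We compute the
$c_{b,j}$ by look-ups, sum over $j$ for each $b$, and apply one Fourier
transform on $(\mathbb{Z}/q\mathbb{Z})^\times$. The total cost is
\[
  \tO\Bigl(M^2\ell+\ell M^4N^2+\frac{qT}{N}\Bigr)
  =\tO\bigl(M^4(\ell q^2T^2)^{1/3}\bigr).
\]
All errors are at most $O(T^2)$ times those for a fixed form,
so~\eqref{final_error} becomes $O(T^{-A-1})$. This proves
Theorem~\ref{thm:level}. \qed

\subsection{Example: Semistable Elliptic Curves}

Let $\mathcal{E}/\mathbb{Q}$ be a semistable elliptic curve of
conductor $\ell\le T$, given by a minimal equation with coefficients of
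size $T^{O(1)}$. It corresponds to a newform of weight $2$ and
squarefree level $\ell$~\cite{Wil,TW}. Schoof's algorithm~\cite{Sch}
and the Hecke relations give the required coefficients in $\tO(\ell)$
operations. Thus $L(\mathcal{E},\chi,1+\I T)$ is computed from the
equation of $\mathcal{E}$ in $O((\ell q^2T^2)^{1/3+\varepsilon})$
operations, for $q\le T^2$ prime to $\ell$. Omitting factors
$T^\varepsilon$, the costs compare as follows:
\[
  \begin{array}{cc|cc}
    \ell&q&\text{approximate functional equation}&
    \text{Theorem~\ref{thm:level}}\\
    \hline\hline
    O(1)&1&T&T^{2/3}\\
    T^{1/2}&1&T^{5/4}&T^{5/6}\\
    O(1)&T&T^2&T^{4/3}\\
    O(1)&T^2&T^3&T^2
  \end{array}
\]

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding Remarks}

We have computed modular $L$-functions in time equal to the cube root
of the analytic conductor, up to an arbitrarily small power. For $q=1$,
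Theorem~\ref{thm:fixed} produces $T^{2/3}$ values at unit spacing in
time $T^{2/3+\varepsilon}$, which is essentially optimal for that task.
We do not know whether $2/3$ is optimal for a single value.

The algorithm needs memory of the same order as its running time. Its
constants grow quickly as $\varepsilon\to0$, and we make no claim about
practical performance. It also visits every reduced residue modulo $q$,
so it gives no saving for a fixed form at bounded height as
$q\to\infty$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Splines and Interpolation}\label{app:spline}

\subsection{Cardinal Splines}

The following facts are classical~\cite{Schoen}. The spline $B$ is the
$(J+2)$-fold convolution of the indicator function of $[0,1]$, and
\[
  \widehat{B}(\theta)=\int_{\mathbb{R}}B(x)\,\E^{-\I\theta x}\dd x
  =\Bigl(\frac{1-\E^{-\I\theta}}{\I\theta}\Bigr)^{J+2}.
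\]
Comparing Fourier transforms gives
\begin{equation}\label{refine}
  B(x)=M\sum_jp_j\,B(Mx-j),\qquad
  \sum_jp_jz^j=\Bigl(\frac{1+z+\dots+z^{M-1}}{M}\Bigr)^{J+2}.
\end{equation}
By Poisson summation,
\[
  \sum_{j\in\mathbb{Z}}B(x-j)\,\E^{-\I\theta(x-j)}
  =\sum_{m\in\mathbb{Z}}\widehat{B}(\theta+2\pi m)\,\E^{2\pi\I mx}.
\]
For real $|\theta|\le1$ we have $|\widehat{B}(\theta)|\asymp1$, while
$\widehat{B}(\theta+2\pi m)\ll|\theta/m|^{J+2}$ for $m\ne0$. Hence,
uniformly in $x\in\mathbb{R}$,
\begin{equation}\label{exponential}
  \E^{\I\theta x}=\frac{1}{\widehat{B}(\theta)}\sum_{j\in\mathbb{Z}}
  \E^{\I\theta j}B(x-j)+O\bigl(|\theta|^{J+2}\bigr).
\end{equation}
The case $\theta=0$ is the partition of unity.

\subsection{Local Interpolation}

Let $\Pi\varphi(x)$ be the value at $x$ of the polynomial which
interpolates $\varphi$ at the $J$ points nearest to $x$ in a grid of
spacing $s$. The Lagrange weights are $O_J(1)$, and polynomials of
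degree less than $J$ are reproduced. Taylor's formula therefore gives
$\varphi-\Pi\varphi\ll_Js^J\sup|\varphi^{(J)}|$.

In three variables we use
\[
  1-\Pi_1\Pi_2\Pi_3=(1-\Pi_1)+\Pi_1(1-\Pi_2)+\Pi_1\Pi_2(1-\Pi_3),
\]
and similarly in two. Thus, if the grid has spacings $s_i$ and the data
have error at most $e$, the interpolated value has error
\begin{equation}\label{interpolation}
  \ll_Je+\sum_is_i^J\,\sup\bigl|\partial_i^J\varphi\bigr| .
\end{equation}
No mixed derivatives are needed.

\section{Archimedean Factors}\label{app:arch}

Let $s=\frac12+\I t$ with $|t-T|\le T^{2/3}$. In the holomorphic case,
Stirling's formula and~\eqref{I_hol} give
\[
  |I_\chi(s)|\asymp t^{\frac{k-1}{2}}\,U^{-\frac k2}\,
  \exp\Bigl(-t\bigl(\tfrac\pi2-\arctan U\bigr)\Bigr)\asymp T^{-1/2}.
\]
We compute $\log I_\chi(s)$ from a bounded number of terms of
Stirling's series.

In the Maass case we insert
$K_\nu(y)=\frac12\int_{\mathbb{R}}\E^{-y\cosh u+\nu u}\dd u$
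into~\eqref{I_Maass}. Since $|\Re\nu|<\frac12$, the double integral
converges absolutely, and
\[
  I^\pm(s)=\frac{\Gamma(s)}{2\,(2\pi)^s}
  \int_{\mathbb{R}}(\cosh u\pm\I U)^{-s}\,\E^{\nu u}\dd u .
\]
We have $|(\cosh u-\I U)^{-s}|\le(\cosh u)^{-1/2}$, so
$I^-(s)\ll\E^{-\pi t/2}$ is negligible. For the other sign,
\begin{equation}\label{I_plus}
  I^+(s)=\frac{\Gamma(s)}{2\,(2\pi\I U)^s}
  \int_{\mathbb{R}}\Bigl(1-\I\,\frac{\cosh u}{U}\Bigr)^{-s}
  \E^{\nu u}\dd u .
\end{equation}
The factor in front has modulus $\asymp T^{-1/2}$, and the integrand
has modulus
\[
  \Bigl(1+\frac{\cosh^2u}{U^2}\Bigr)^{-1/4}
  \exp\Bigl(-t\arctan\frac{\cosh u}{U}+u\,\Re\nu\Bigr).
\]
The range $\cosh u\ge U$ contributes $O(U^{1/2}\E^{-\pi t/4})$. On the
remaining range the integrand is at most
$\exp(-\frac\omega2\cosh u+\frac12|u|)$ for large $T$. As $T\to\infty$
we have $t/U\to\omega$ uniformly, and the integrand tends to
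$\E^{-\omega\cosh u+\nu u}$. By dominated convergence the integral
in~\eqref{I_plus} tends to $2K_\nu(\omega)\ne0$, uniformly in $t$. This
proves~\eqref{I_size}.

To compute the integral we restrict it to $\cosh u\le\log^2T$, with
negligible error. There every derivative of fixed order of the
integrand is $\tO(1)$. Piecewise polynomial quadrature with step $1/M$
and sufficiently large fixed degree gives any prescribed power of
$T^{-1}$ in $\tO(M)$ operations.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
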